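\documentclass[a4paper]{report}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{corfam}{Corollary~\ref{cor:families}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\epsilon}

\title{The Harder-Narasimhan decomposition\\ of a polarised surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\large\bf Abstract}\end{center}

We determine the form of the optimal destabiliser, and with it the infimum of the Calabi functional, for every polarised surface which is either minimal or not ruled. No symmetry is assumed. A surface of non-negative Kodaira dimension splits canonically into one K-semistable pair birational to it, finitely many ruled pieces and finitely many collapsing necks. The complexity of the splitting is bounded in terms of the Hilbert polynomial. As a consequence the infimum is Zariski upper semicontinuous in families of such surfaces, and K-semistability is Zariski open.

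\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

Let $(X,L)$ be a smooth polarised complex surface. This paper is about the number
\[ I(X,L)=\inf_{\omega\in c_1(L)}\int_X S(\omega)^2\,\omega^2, \]
and about the degeneration of $X$ which is responsible for it. Donaldson~\cite{Don05} bounded $I$ from below using test-configurations and conjectured that his bound is sharp.

In his thesis~\cite{Sz06}, Sz\'ekelyhidi settled this for a ruled surface over a curve of genus two. His result has two parts. One is the equality conjectured by Donaldson. The other is a description of the optimal degeneration: an unstable surface splits into two pieces with complete extremal metrics, which may be separated by a collapsing neck. He suggested that unstable varieties in general should split in a similar way, as vector bundles do under the Harder-Narasimhan filtration (see also~\cite{Don02}).

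The first part is now known for all polarised manifolds, by Hisamoto~\cite{His26}. Related results are due to Li-Wang~\cite{LW} and Zhang~\cite{Zh}, following the work of Boucksom-Jonsson~\cite{BJ25} and Trusiani~\cite{Tru} on the existence problem. Much less is known about the second part. Xia~\cite{Xia} showed that there is a unique optimal destabiliser among finite energy geodesic rays, but such a ray need not have any finite description. For toric varieties it is a convex function on the moment polytope~\cite{Sz08,LSY}, which gives a finite decomposition if it happens to be piecewise linear.

Here we extend the second part from one ruled surface to all minimal surfaces and to all surfaces which are not ruled. The main case is that of non-negative Kodaira dimension, where there is no Hamiltonian symmetry to use. Such surfaces can be unstable, as Ross~\cite{Ross} discovered for products of curves.

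The closest earlier work without symmetry is that of Ross-Thomas~\cite{RT}, who analysed test-configurations through divisors on a resolution, and of Panov-Ross~\cite{PR}, who studied when a single divisor destabilises a surface. Our formula for the Futaki invariant is a form of the valuative formulae of Dervan-Legendre~\cite{DL} and Boucksom-Jonsson~\cite{BJ23}. Improving a test-configuration by birational operations is an idea of Li-Xu~\cite{LX}, and bounding the degree of a boundary by an adjoint volume is an idea of Hacon-McKernan-Xu~\cite{HMX}.

The results leave three things open. We do not treat non-minimal ruled surfaces. The semistability of the ruled pieces is proved only for test-configurations given by functions of the moment map. Finally, we construct complete extremal metrics only on those pieces to which the momentum construction applies.

\subsection*{Chapter summary}

In Chapter~\ref{chap:tc} we rewrite test-configurations as \emph{convex families}. These are effective divisors $D_t=\sum x_i(t)E_i$, $t\geq t_0$, on a blowup of $X$, with convex coefficients and with $P_t=L-D_t$ nef. The parameter $-t$ plays the role of the scalar curvature. A convex family gives a lower bound for $I(X,L)$, and it is \emph{optimal} if this bound is sharp. Chapter~\ref{chap:finite} contains the main result.

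\begin{thmmain}
A polarised surface of non-negative Kodaira dimension has a unique optimal convex family. It is supported on the total transform of a reduced curve $C\subset X$ in the minimal log resolution of $C$. There are $0\leq t_0<\dots<t_N$ such that $D_t=0$ for $t\geq t_N$ and each $x_i$ has the form $a+bt+c/t$ on each $(t_j,t_{j+1})$. The numbers $L\cdot C$, $N$ and $1/P_{t_0}^2$ are bounded in terms of $L^2$ and $K_X\cdot L$, and
\[ I(X,L)=t_0^2\,P_{t_0}^2+2\sum_i\int_{t_0}^{t_N}t^2\,(P_t\cdot E_i)\,|x_i'|\,dt. \]
\end{thmmain}

In Chapter~\ref{chap:pieces} we identify the terms of this formula. The first comes from a K-semistable pair birational to $X$, with average scalar curvature $-t_0$. The others come from finitely many ruled pieces, on which $x_i$ is affine, and finitely many necks, on which $t\,P_t\cdot E_i$ is constant. We then deduce

\begin{corfam}
In a smooth algebraic family of polarised surfaces of non-negative Kodaira dimension, $I$ takes finitely many values and is Zariski upper semicontinuous. In particular K-semistability is Zariski open.
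\end{corfam}

\noindent We also show that $I(X,L)$ is an algebraic number precisely when there is no neck. Chapter~\ref{chap:ruled} deals with the remaining minimal surfaces, including the one in~\cite{Sz06}.

\chapter{Test-configurations on a surface}\label{chap:tc}

This chapter turns the computation of $I(X,L)$ into a problem about divisors. It applies to any smooth polarised surface.

\section{The Calabi functional}

We normalise the Ricci form to represent $c_1(X)$ and set $S=2\,\mathrm{Ric}\wedge\omega/\omega^2$. With $V=L^2$, the average of $S$ is $\hat S=-2K_X\cdot L/V$. A \emph{model} is a smooth projective surface $Y$ with a birational morphism to $X$. We write $K$ for the canonical class of the model in use, and we suppress pullbacks.

Test-configurations $(\mathcal X,\cL)$ are normal, relatively ample, $\Q$-polarised and compactified over $\PP^1$. We use the following facts from~\cite{BHJ,BJ22}. A test-configuration is determined by a function $\phi$ on the divisorial valuations of $X$. The functions which occur are exactly
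\begin{equation}\label{eq:FS}
\phi(v)=\max_j\{-t_j-v(D^j)\},
\end{equation}
where the $t_j$ are rational and the $D^j$ are finitely many effective $\Q$-divisors on a model, one of them zero, with $L-D^j$ semiample. A section $\sigma$ of $kL$ has weight at least $\lambda$ in the associated filtration if $v(\sigma)+k\phi(v)\geq\lambda$ for all $v$.

Let $\nu$ be the Duistermaat-Heckman measure, scaled to have mass $V$. Its mean is $e=\cL^3/3V$, and $\|\phi\|$ denotes its standard deviation. The non-Archimedean Mabuchi functional is
\[ M(\phi)=V^{-1}K^{\log}_{\mathcal X/\PP^1}\cdot\cL^2+\hat Se. \]
It is the Donaldson-Futaki invariant if the central fibre is reduced.

\begin{thm}[Donaldson~\cite{Don05}, Hisamoto~\cite{His26}]\label{thm:DH}
We have
\[ \inf_\omega\Big(\frac1V\int_X(S-\hat S)^2\omega^2\Big)^{1/2}
=\max\Big\{0,\ \sup_{\|\phi\|\neq0}\frac{-M(\phi)}{\|\phi\|}\Big\}. \]
\end{thm}

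\noindent Define
\begin{equation}\label{eq:Wphi}
W(\phi)=-2K^{\log}_{\mathcal X/\PP^1}\cdot\cL^2-\int s^2\,d\nu(s)
=V\big(-2M(\phi)-\|\phi\|^2+2\hat Se-e^2\big).
\end{equation}
Optimising over rescalings and translations of $\phi$, the theorem becomes $I(X,L)=\sup_\phi W(\phi)$.

\section{Convex families}

\begin{defn}
A \emph{convex family} consists of a number $t_0\in\R$, finitely many irreducible curves $E_i$ on a model $Y$, and $\R$-divisors $D_t=\sum x_i(t)E_i$ for $t\geq t_0$. We require that the $x_i$ are continuous, convex and zero for large $t$, and that $P_t=L-D_t$ is nef.
\end{defn}

The $x_i$ are automatically non-negative and non-increasing. Let $B_t$ be the reduced divisor formed by the support of $D_t$ and all exceptional curves of $Y\to X$. An exceptional curve $E$ outside the support satisfies $0\leq P_t\cdot E=-D_t\cdot E$. It is therefore orthogonal to $P_t$ and disjoint from the support. Put
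\begin{equation}\label{eq:W}
w_t=2tP_t^2-4(K+B_t)\cdot P_t,\qquad
W(D)=4T\,K\cdot L-T^2V+\int_{t_0}^Tw_t\,dt,
\end{equation}
where $T$ is any number with $D_T=0$. Let $\nu_D$ be the measure with $\nu_D[-t,\infty)=P_t^2$ for $t\geq t_0$ and with no mass above $-t_0$, and let
\[ \phi_D(v)=\max_{t\geq t_0}\{-t-v(D_t)\}. \]
By the projection formula none of these changes if we pull $D$ back to a higher model, and we identify $D$ with its pullbacks.

\begin{prop}\label{prop:dictionary}
Every test-configuration is of the form $\phi_D$ for a convex family with $W(\phi_D)=W(D)$ and $\nu=\nu_D$. Conversely, for every convex family $D$ there are uniformly bounded test-configurations $\phi_n\to\phi_D$ (pointwise) with $W(\phi_n)\to W(D)$ and $\nu_n\to\nu_D$. Hence $I(X,L)=\sup_DW(D)$.
\end{prop}

\begin{proof}
Let $\phi$ be as in~\eqref{eq:FS}, with the $D^j$ supported on a simple normal crossing divisor $\sum E_i$. For $t\geq t_0=\min t_j$ let $x_v(t)$ be the least value of $\sum\lambda_jv(D^j)$ over convex combinations with $\sum\lambda_jt_j\leq t$. This is convex and piecewise linear in $t$.

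On the monomial valuations at a node, $v\mapsto x_v(t)$ is the support function of a slice of a fixed rational polyhedron in $\R^3$. The edges of these slices have finitely many directions. After blowing up nodes repeatedly we may thus assume that this function is linear at each node, for all $t$. Then $D_t=\sum x_{E_i}(t)E_i$ satisfies $v(D_t)=x_v(t)$ for every $v$, so that $\phi=\phi_D$. Given a curve $\Gamma$, choose $\lambda$ computing $x_\Gamma(t)$. Then $P_t\cdot\Gamma\geq(L-\sum\lambda_jD^j)\cdot\Gamma\geq0$, so $P_t$ is nef.

The sections of $kL$ of weight at least $-kt$ are those vanishing along $kD_t$. So $\nu=\nu_D$, and
\begin{equation}\label{eq:moments}
\frac{\cL^3}3=-TL^2+\int_{t_0}^TP_t^2\,dt,\qquad
\int s^2d\nu=T^2V-\int_{t_0}^T2tP_t^2\,dt.
\end{equation}

The local Newton polyhedra $\{t\geq t_0,\ y_i\geq x_i(t)\}$ define a toroidal modification $\cY$ of $Y\times\PP^1$, with a divisor which agrees with $\cL$ on a common resolution. By the projection formula we can compute $K^{\log}\cdot\cL^2$ on $\cY$. There the first identity in~\eqref{eq:moments} holds for any class on $Y$ in place of $L$, since it holds for sufficiently ample classes and both sides are polynomial.

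Each component $F$ of the central fibre of $\cY$, other than $Y$, comes from a piece of some $x_i$ with slope $-1/c<0$. Its valuation is $c\cdot\mathrm{ord}_{E_i}$, which has log discrepancy $c$. So the coefficient of $F$ in $K^{\log}_{\cY/\PP^1}-K_Y$ is $c$ times the multiplicity of $F$. Adding $\ep K^{\log}$ to $\cL$ therefore replaces $L$ by $L+\ep K$ and each $x_i$ by $\max\{x_i-\ep,0\}$. (If necessary we pass to the small modification of $\cY$ given by these functions, which is the same for all small $\ep>0$.) Differentiating in $\ep$ gives
\[ K^{\log}\cdot\cL^2=-2T\,K\cdot L+2\int_{t_0}^T(K+B_t)\cdot P_t\,dt, \]
and so $W(\phi)=W(D)$.

Conversely, let $D$ be a convex family, and take $T>t_0$ rational with $D_T=0$. Choose an effective exceptional $\Q$-divisor $G$ with $L-G$ ample, and replace $D_t$ on $[t_0,T]$ by
\[ (1-\ep)D_t+\ep\,\frac{T-t}{T-t_0}\,G. \]
Now $P_t$ is ample for $t<T$, and $B_t$ is unchanged. Increase $t_0$ slightly to a rational number and interpolate linearly on a fine rational subdivision. Then move the values at the vertices to rational ones, keeping convexity, ampleness and the zero coefficients. The resulting function has the form~\eqref{eq:FS}, and the computation above applies to it. These approximations converge as required.
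\end{proof}

We call $D$ \emph{optimal} if $W(D)=I(X,L)$. The next lemma collects some consequences of the general theory. Its last part says that an optimal family gives the limiting distribution of the scalar curvature along every minimising sequence.

\begin{lem}\label{lem:optimal}
There is at most one optimal family $D$. It satisfies
\begin{equation}\label{eq:formula}
I(X,L)=\int s^2d\nu_D=t_0^2P_{t_0}^2+2\sum_i\int t^2(P_t\cdot E_i)\,|x_i'|\,dt.
\end{equation}
Moreover every metric in $c_1(L)$ satisfies $\int S^2\omega^2\geq I(X,L)+d(S_*\omega^2,\nu_D)^2$, where $d$ is the quadratic Wasserstein distance.
\end{lem}

\begin{proof}
The family $D_{t/\lambda}$ has $W=\lambda A-\lambda^2\int s^2d\nu_D$ for some constant $A$. This is maximal at $\lambda=1$, which gives~\eqref{eq:formula}.

Let $\phi_n$ be as in Proposition~\ref{prop:dictionary}. Their energies converge, so $\phi_n\to\phi_D$ strongly. By~\cite{BJ25} the associated geodesic rays converge for the $L^1$ metric, and the slope of the Mabuchi functional along them is $M$, which is lower semicontinuous. The rays also converge for the $L^2$ metric, because their speeds are bounded. So the right side of~\eqref{eq:Wphi} at $\phi_D$ is at least $I(X,L)$.

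Let $\delta$ be the common value in Theorem~\ref{thm:DH}. By~\cite{Xia} every ray has $-M\leq\delta\|\cdot\|$, and if $\delta>0$ then equality holds for at most one ray of mean zero and given norm. It follows that $\phi_D-\hat S$ has mean zero and norm $\delta$, and is uniquely determined. The Legendre transform of $c\mapsto\phi_D(cv)$ then determines $t\mapsto v(D_t)$.

Finally let $g$ be the initial velocity of the ray of $\phi_n$ starting from $\omega$. Then $g_*\omega^2=\nu_n$ by~\cite{His16}, and $VM(\phi_n)\geq-\int g(S-\hat S)\omega^2$ by convexity of the Mabuchi functional~\cite{BB}. Hence $W(\phi_n)\leq\int S^2\omega^2-\int(S-g)^2\omega^2$. Now let $n\to\infty$.
\end{proof}

We will also need a way of restoring nefness. Suppose that $D$ has all the properties of a convex family, except that $L-D_t$ is big rather than nef. The \emph{nef envelope} of $D$ is obtained by adding to $D_t$ the negative part of the Zariski decomposition of $L-D_t$. This is the least divisor $D'\geq D_t$ with $L-D'$ nef, so it is convex in $t$. Zariski decomposition is continuous and locally piecewise linear on the big cone~\cite{BKS}, so the envelope is a convex family. The added curves are orthogonal to the positive part, so their presence in $B_t$ does not affect $w_t$.

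\chapter{The optimal family}\label{chap:finite}

In this chapter and the next, $X$ has non-negative Kodaira dimension. We first confine the problem to boundedly many curves. We then study the resulting variational problem in one variable.

\section{Bounding the support}

Fix $m$ with $mL$ very ample and $mL-K_X$ nef. Polarised surfaces with given $L^2$ and $K_X\cdot L$ form a bounded family~\cite{KoMa}, so $m$ can be chosen to depend only on these two numbers. The word \emph{bounded} will always mean bounded in terms of them.

For a convex family we have $(K+B_t)\cdot P_t\geq K_X\cdot P_t$ and $K_X\cdot D_t\leq mL\cdot D_t\leq m(V-P_t^2)$. Therefore
\begin{equation}\label{eq:tail}
w_t-(2tV-4K\cdot L)\leq-(2t-4m)(V-P_t^2).
\end{equation}
Note that $W(D)$ is $4t_0K\cdot L-t_0^2V$ plus the integral of the left side over $[t_0,\infty)$.

We also have
\begin{equation}\label{eq:alpha}
(K+B_t)\cdot P_t\geq\frac{D_t\cdot P_t}{mV}=\frac{L\cdot P_t-P_t^2}{mV}\geq0.
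\end{equation}
Indeed $(1+\ep)L-D_t$ is big, so $D_t$ is dominated by the pullback of an effective divisor $\Delta\equiv(1+\ep)L$ on $X$. The multiplicity of $\Delta$ at any point is at most $(1+\ep)mV$, so $\Delta$ divided by this number is log canonical. Thus $D_t\leq mV(K_{Y/X}+B_t)$. Since $K_X\cdot P_t\geq0$, we get~\eqref{eq:alpha}.

\begin{prop}\label{prop:bounded}
For every convex family there is another, with $W$ at least as large, such that
\begin{enumerate}
\item $0\leq t_0\leq2m$ and $P_{t_0}^2\geq v_0:=V/(1+m^2V)^2$;
\item it is supported on the total transform of a reduced curve $C\subset X$ of bounded degree (possibly empty), in the minimal log resolution $Y_C$ of $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Restricting the family to $[t_1,\infty)$ lowers $W$ by $\int_{t_0}^{t_1}w_t\,dt$. Replace $t_0$ by the largest $t_1$ for which this restriction has maximal $W$. If now $t_0\geq2m$, then by~\eqref{eq:tail} the family is no better than $D=0$ starting at $-\hat S\in[0,2m]$, and we are done.

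Otherwise $w_t>0$ for some sequence of $t$ decreasing to $t_0$. For these $t$, inequality~\eqref{eq:alpha} gives
\[ t>0,\qquad P_t^2>0,\qquad L\cdot P_t\leq(1+tmV/2)P_t^2. \]
The Hodge inequality $VP_t^2\leq(L\cdot P_t)^2$ then gives (1). Write $P=P_{t_0}$ and $B=B_{t_0}$. Since $B_t=B$ for $t$ near $t_0$, we also obtain
\begin{equation}\label{eq:top}
(K+B)\cdot P\leq t_0P^2/2\leq mV.
\end{equation}
This controls the whole family, because $B$ contains every $B_t$.

Let $C$ be the divisor on $X$ obtained by pushing $B$ forward. We may assume that $B$ has simple normal crossings and that $Y$ dominates $Y_C$. Run the $(K+B)$-minimal model program over $X$, ending with a pair $(Y',B')$. By the cone theorem~\cite{KM} negative extremal rays have length at most $4$, so $K_{Y'}+B'+4L$ is nef. Let $A$ be its pullback to $Y$. Then $K+B+4L-A$ is effective and exceptional, so $A\cdot P\leq(m+4)V$ by~\eqref{eq:top}. For nef classes the Hodge index theorem gives $(A\cdot L)P^2\leq2(A\cdot P)(L\cdot P)$. Hence
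\[ L\cdot C\leq A\cdot L\leq2(m+4)V(1+m^2V). \]

Finally push the family forward to $Y_C$, and denote the result by bars. The coefficients are still convex, $\bar P_t$ is nef, and $\bar P_t^2\geq P_t^2$. The pair $(Y_C,\bar B_t)$ is log canonical, so $K_Y+B_t\geq K_{Y_C}+\bar B_t$ on $Y$. Therefore
\[ (K_Y+B_t)\cdot P_t\geq(K_{Y_C}+\bar B_t)\cdot\bar P_t. \]
Since $t\geq0$, we conclude that $\bar w_t\geq w_t$.
\end{proof}

For $C$ as in the proposition, let $E_1,\dots,E_r$ be the components of its total transform in $Y_C$, and put
\[ \Omega_C=\Big\{x\in\R^r_{\geq0}:\ P=L-\sum x_iE_i\text{ is nef and }P^2\geq v_0\Big\}. \]
Let $\cC_C$ be the class of families $x(t)$, $t\geq t_0$, with $t_0\in[0,2m]$ and $x(t)\in\Omega_C$, in which the $x_i$ are continuous, convex and tend to zero. For the moment we do not ask that they vanish for large $t$. By~\eqref{eq:tail}, $W$ is still defined on $\cC_C$, with values in $[-\infty,\infty)$.

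The \emph{type} of $C$ consists of the set $\Omega_C$ and the numbers $E_i\cdot E_j$, $K\cdot E_i$ and $L\cdot E_i$. Together with $V$ and $K\cdot L$, it determines $\cC_C$ and $W$.

\begin{lem}\label{lem:types}
The types belong to a finite list depending only on $L^2$ and $K_X\cdot L$, and each $\Omega_C$ is compact and semialgebraic over $\Q$. The functional $W$ attains its supremum on $\bigcup_C\cC_C$.
\end{lem}

\begin{proof}
The pairs $(X,C)$ form a bounded family, so $r$ and the intersection numbers are bounded. So is $\Omega_C$, by the proof of~\eqref{eq:alpha}.

Suppose that $P=L-\sum x_iE_i$ has $x\geq0$, $P^2\geq v_0$ and $L\cdot P>0$. Let $\Gamma$ be an irreducible curve with $P\cdot\Gamma<0$. Choose $a>0$ so that $\Gamma'=\Gamma+aL$ is orthogonal to $P$. The Cauchy-Schwarz inequality in the negative definite space $P^\perp$ gives
\[ (L\cdot\Gamma)^2\leq(L\cdot\Gamma')^2\leq-\Gamma'^2\,\frac{(L\cdot P)^2}{P^2}
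\leq-\Gamma^2\,\frac{V^2}{v_0}. \]
By adjunction $-\Gamma^2\leq2+K\cdot\Gamma$. If $\Gamma$ is not one of the $E_i$ then $K\cdot\Gamma\leq(r+1)mL\cdot\Gamma$, since each blowup adds a multiplicity of $\Gamma$. So $L\cdot\Gamma$ is bounded, and hence so are the $E_i\cdot\Gamma$. Thus $\Omega_C$ is cut out by $P^2\geq v_0$ and by linear inequalities with bounded integer coefficients. This proves the first statement.

We can now take a maximising sequence of a fixed type. Along a subsequence $t_0$ converges, and the $x_i$ converge locally uniformly on $(t_0,\infty)$. Extend the limit continuously to $t_0$. Supports can only shrink in the limit and $P_t$ is nef, so $w_t$ is upper semicontinuous. By~\eqref{eq:tail} and Fatou's lemma, so is $W$.

In particular the limit has $W>-\infty$, which forces $P_t^2\to V$. Then $D_\infty=\lim D_t$ has $L\cdot D_\infty=D_\infty^2=0$, so $D_\infty=0$. Hence the limit lies in $\cC_C$.
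\end{proof}

\section{The shape of the maximiser}

Fix a maximiser from Lemma~\ref{lem:types}, and write $Q_i(t)=P_t\cdot E_i\geq0$. Distinct curves meet non-negatively and all the $x_j$ are convex, so
\begin{equation}\label{eq:concave}
Q_i\text{ is concave on any interval where }x_i\text{ is affine.}
\end{equation}

Let $J\subset(t_0,\infty)$ be an open interval on which $B_t=B$ is constant. Let $Z(t)$ be the set of components of $B$ orthogonal to $P_t$. Its intersection matrix is negative definite, since $P_t^2>0$. Suppose that $Z\subset Z(t)$ for all $t\in J$. For a component $E_i$ of $B$ not in $Z$, let $E_i^Z$ be the sum of $E_i$ and the combination of curves in $Z$ which makes it orthogonal to $Z$. This combination is effective. Put
\[ k_i=(K+B)\cdot E_i^Z. \]
On $J$ the divisor $D_t$ differs from $\sum_{i\notin Z}x_iE_i^Z$ by a constant.

We compare $D_t$ with $D_t+\sum_{i\notin Z}\delta_i(t)E_i^Z$, where the $\delta_i$ have compact support in $J$ and the $x_i+\delta_i$ are convex. All coefficients of the new family are convex, hence non-increasing. Its $P_t$ is therefore non-negative on curves outside $B$, by comparison with an earlier time in $J$. So the new family lies in $\cC_C$ provided that the new degrees $\tilde Q_i$, for $i\notin Z$, are non-negative. In that case maximality and~\eqref{eq:W} give
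\begin{equation}\label{eq:compare}
\sum_{i\notin Z}\int\Big(t\,\frac{Q_i+\tilde Q_i}2-k_i\Big)\delta_i\,dt\geq0.
\end{equation}

\begin{lem}\label{lem:Z}
After removing boundedly many points from $(t_0,\infty)$, both $B_t$ and $Z(t)$ are locally constant.
\end{lem}

\begin{proof}
The divisor $B_t$ changes at most $r$ times. Take $J$ and $Z$ as above. We argue by induction on the number of components of $B$ outside $Z$.

Suppose first that $k_i\leq0$ and $Q_i(a)=Q_i(b)=0$, with $a<b$ in $J$. Then $e_i=-(E_i^Z)^2$ is positive. The function $y=x_i-Q_i/e_i$ is a constant plus a non-negative combination of the other $x_j$, so it is convex on $J$. It lies below $x_i$ and touches it at $a$ and $b$. Replacing $x_i$ by $y$ on $[a,b]$ therefore preserves convexity. It makes $\tilde Q_i=0$ there and does not lower any other $Q_j$. By~\eqref{eq:compare},
\[ \int_a^b(tQ_i/2-k_i)\,Q_i\,dt\leq0, \]
so $Q_i=0$ on $[a,b]$. Thus the zero set of $Q_i$ in $J$ is connected whenever $k_i\leq0$.

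Cut $J$ at the endpoints of these zero sets. On a subinterval where one of these $Q_i$ vanishes identically, we enlarge $Z$ and use the induction hypothesis. On any other subinterval, $Q_i$ can vanish only if $k_i>0$.

Take a point $t_*$ of such a subinterval, and let $Z'$ be the set of $i\notin Z$ with $Q_i(t_*)=0$. On a short interval around $t_*$ replace every $x_i$ with $i\in Z'$ by its chord. For $i\in Z'$ the new degree $\tilde Q_i$ is concave there and non-negative at the endpoints, so it is non-negative. The other degrees remain positive. For $i\in Z'$ the bracket in~\eqref{eq:compare} is close to $-k_i<0$, while $\delta_i\geq0$. Hence $\delta_i=0$. By~\eqref{eq:concave} these $Q_i$ are concave near $t_*$, so they vanish near $t_*$. The zero set of each $Q_i$ is thus open and closed in the subinterval, and $Z(t)$ is constant there.
\end{proof}

\begin{lem}\label{lem:nogap}
Suppose that $B_t$ and $Z(t)=Z$ are constant on $J$, and let $E_i\subset B$ lie outside $Z$. Then the support $\Sigma$ of the measure $x_i''$ in $J$ is connected. If $\Sigma$ has more than one point then $tQ_i=k_i$ on $\Sigma$.
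\end{lem}

\begin{proof}
Choose $H$ on $J$ with $H''=tQ_i-k_i$. Let $\mu$ and $\mu'$ be probability measures with compact support in $J$ and the same barycentre, with $\mu$ dominated by a multiple of $x_i''$. There is a compactly supported $\delta$ with $\delta''=\mu'-\mu$. For small $\ep>0$ the function $x_i+\ep\delta$ is convex, and the degrees outside $Z$ stay positive. So~\eqref{eq:compare} gives
\[ \int H\,d\mu'\geq\int H\,d\mu. \]
By approximation this also holds when $\mu$ is finitely supported in $\Sigma$.

Taking $\mu$ to be a point mass, we see that $H$ lies above its tangent line at each point of $\Sigma$. Taking $\mu$ supported at two points $a<b$ of $\Sigma$ and $\mu'$ a point mass, we see that $H$ lies above its chord on $[a,b]$. So this chord is the tangent at both $a$ and $b$. If $\Sigma$ has more than one point, we may therefore subtract an affine function to get $H\geq0$, with $H=0$ on $\Sigma$.

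Suppose that $a<b$ lie in $\Sigma$ and that $(a,b)$ is disjoint from $\Sigma$. Then $H'(a)=H'(b)=0$, and $H''\geq0$ at $a$ and $b$. If $k_i\leq0$ then $H''>0$ on $(a,b)$. If $k_i>0$ then $H''/t=Q_i-k_i/t$ is strictly concave by~\eqref{eq:concave}, and again $H''>0$ on $(a,b)$. Both cases contradict $H'(a)=H'(b)$. So $\Sigma$ is an interval, and $H''=0$ on it.
\end{proof}

\begin{thm}\label{thm:main}
A polarised surface of non-negative Kodaira dimension has a unique optimal convex family. It is supported on the total transform of a reduced curve $C\subset X$ in $Y_C$. There are $0\leq t_0<\dots<t_N$ such that $D_t=0$ for $t\geq t_N$ and each $x_i$ has the form $a+bt+c/t$ on each $(t_j,t_{j+1})$. The numbers $L\cdot C$, $N$ and $1/P_{t_0}^2$ are bounded, and $I(X,L)$ is given by~\eqref{eq:formula}.
\end{thm}

\begin{proof}
The two lemmas divide $(t_0,\infty)$ into boundedly many intervals. On each of them $B_t$ and $Z(t)$ are constant, and every component $E_i$ of $B_t$ outside $Z$ has either $x_i$ affine or $Q_i=k_i/t$ with $k_i>0$. Let $\Lambda$ be the set of indices of the second kind. For $i\in\Lambda$ we have
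\[ \sum_{j\in\Lambda}(E_i^Z\cdot E_j^Z)\,x_j''=-Q_i''=-2k_i/t^3. \]
After integrating over a subinterval, we see that the symmetric matrix $(E_i^Z\cdot E_j^Z)_{i,j\in\Lambda}$ maps a non-negative vector to a strictly negative one. Its off-diagonal entries are non-negative, so it is negative definite. We can therefore solve for the $x_j''$. Every coefficient of $D_t$ then has the form $a+bt+c/t$, with $c$ rational.

On the unbounded interval this gives $D_t=D'/t$ for a fixed effective $D'$. If $D'\neq0$ then $V-P_t^2$ is at least a positive multiple of $t^{-2}$, and~\eqref{eq:tail} gives $W=-\infty$. So $D'=0$ and the maximiser is a convex family. It is optimal by Propositions~\ref{prop:dictionary} and~\ref{prop:bounded}. The rest is Lemma~\ref{lem:optimal}.
\end{proof}

\chapter{The decomposition}\label{chap:pieces}

Let $D$ be the optimal family of Theorem~\ref{thm:main}. The volume splits as
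\[ V=P_{t_0}^2+2\sum_i\int Q_i\,|x_i'|\,dt. \]
We now describe the pieces which carry these volumes, and draw some consequences.

\section{The main piece}

The first term is the volume of the pair $(Y,B)$, where $B=B_{t_0}$, with the big and nef class $P=P_{t_0}$. Consider a convex family $\Delta_s$, $s\geq0$, for $(Y,P)$, defined as before with $P$ in place of $L$. After rescaling we may assume that $\Delta_1=0$. Let $B'_s$ consist of the support of $\Delta_s$, the strict transform of $B$ and the exceptional curves, and put
\[ F(\Delta)=\int_0^1\Big[2(K+B'_s)\cdot(P-\Delta_s)-t_0(P-\Delta_s)^2\Big]\,ds. \]

\begin{thm}
The pair $(Y,B,P)$ is K-semistable with average scalar curvature $-t_0$, in the sense that $t_0P^2=2(K+B)\cdot P$ and $F(\Delta)\geq0$ for every $\Delta$.
\end{thm}\noindent For rational ample $P$, the computation in Proposition~\ref{prop:dictionary} with $K+B$ in place of $K$ shows that $F/P^2$ is the Mabuchi invariant with cone angle zero along $B$. This is the invariant which~\cite{Sz06} relates to complete metrics on $Y\setminus B$.

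\begin{proof}
Since $F(\lambda\Delta)\to F(\Delta)$ as $\lambda\to1^-$, we may assume that every $P-\Delta_s$ is big. The right derivative of $D_t$ at $t_0$ is finite by Theorem~\ref{thm:main}; call it $-R$. Extend $D$ to $[t_0-\ep,t_0]$ by
\[ D_t=D_{t_0}+(t_0-t)R+\Delta_{1-(t_0-t)/\ep}. \]
The coefficients are convex, and $L-D_t$ is big for small $\ep$. Passing to the nef envelope changes the classes by $O(\ep)$. We obtain a convex family with
\[ W\geq W(D)-2\ep F(\Delta)-O(\ep^2), \]
so $F(\Delta)\geq0$. The case $\Delta=0$ gives $w_{t_0}\leq0$, and restricting $D$ to $[t_0+\ep,\infty)$ gives $w_{t_0}\geq0$.
\end{proof}

\section{Ruled pieces and necks}

Fix a curve $E=E_i$ and write $x=x_i$ and $Q=Q_i$. Where $x$ and $Q$ are positive, let $k(t)=(K+B_t)\cdot E^{Z(t)}$. This is the degree of the log canonical class on $E$ after the curves in $Z(t)$ have been contracted. By the proof of Theorem~\ref{thm:main}, the closure of the set where $xQ>0$ is a union of boundedly many intervals of two kinds.

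A \emph{neck} is an interval on which $k$ is constant and $tQ=k$. There $-t=-k/Q$ is the scalar curvature of a hyperbolic curve of area $Q$ and log canonical degree $k$. This is the behaviour of the collapsing region in~\cite{Sz06}.

A \emph{ruled piece} is a maximal interval $[a,b]$ on which $x$ is affine and non-zero, provided that $Q$ does not vanish identically on it. Then $Q>0$ on $(a,b)$ by~\eqref{eq:concave}. When $D$ comes from a test-configuration, a ruled piece corresponds to a component of the central fibre. This component is a $\mathbf{C}^*$-surface with moment map $x$, whose reductions are copies of $E$ of area $Q$.

Put $\theta=1$ if $x(b)=0$ and $\theta=0$ otherwise. Following the formula for toric bundles in~\cite{Sz06}, we define the Futaki invariant of a continuous convex function $f$ on $[a,b]$, relative to the affine function $-t$, to be
\[ F_{[a,b]}(f)=\int_a^b(tQ-k)\,f\,|x'|\,dt+\theta\,Q(b)f(b). \]

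\begin{thm}\label{thm:ruledpiece}
On every ruled piece, $F_{[a,b]}(f)\geq0$ for all continuous convex $f$. In particular $F_{[a,b]}$ vanishes on affine functions, so $-t$ is the extremal affine function of the piece.
\end{thm}

\begin{proof}
We will vary $x$ and let the curves in $Z(t)$ follow it. For $j\neq i$ let $x_j^\flat\leq x_j$ be the supremum of $0$ and the supporting lines of $x_j$ at points $t>t_0$ where $Q_j>0$. Together with $x$ these functions define divisors $D_t^\flat$. The difference $D_t-D_t^\flat$ is supported on $Z(t)$, so $P_t$ is the positive part of $L-D^\flat_t$.

Let $t\in(a,b)$ be different from the points of subdivision, and suppose that $E_j\in Z(t)$ occurs in $E^{Z(t)}$. We claim that $x_j^\flat(t)<x_j(t)$. First, $x_j(t)>0$. This is because $E_j$ is joined to $E$ by a chain in $Z(t)$, and components of $B_t$ outside the support of $D_t$ are disjoint from that support.

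So if equality held, $x_j$ would agree at $t$ with a limit of its supporting lines at points where $Q_j>0$. Now $Q_j$ cannot tend to zero at the end of a neck. Hence $x_j$ would be affine on an interval on which $Q_j$ is positive somewhere and vanishes on a subinterval. This contradicts~\eqref{eq:concave}, and proves the claim. It follows that for small $|\delta|$ the positive part of $L-D_t^\flat-\delta E$ is $P_t-\delta E^{Z(t)}$.

Now let $y_\ep$ be convex functions, vanishing for large $t$, such that $(y_\ep-x)/\ep$ is bounded and tends to $f\cdot1_{[a,b]}$ almost everywhere. Suppose also that the endpoint of the support moves by $\ep\theta f(b)/|x'|+o(\ep)$, where $x'$ is the slope on $[a,b]$. Replace $x$ by $y_\ep$ in $D^\flat$ and take the nef envelope. By~\eqref{eq:W} and dominated convergence, the new family has
\[ W\geq W(D)-4\ep\,F_{[a,b]}(f)/|x'|-o(\ep). \]
The boundary term comes from the summand $E\cdot P_t$ of $B_t\cdot P_t$, on the short interval where the supports differ. So $F_{[a,b]}(f)\geq0$ whenever such $y_\ep$ exist.

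For $f=1$ take $y_\ep=\max\{x,\ell+\ep\}$, where $\ell$ is the affine function equal to $x$ on $[a,b]$.

Next let $f\leq0$ be convex and Lipschitz, with $f(a)=0$, and with $f(b)=0$ if $\theta=0$. If $\theta=0$, take $y_\ep$ to be the largest convex function below $x+\ep f1_{[a,b]}$. If $\theta=1$, first continue $x$ and $f$ affinely to $[a,b+1]$, do the same on $[t_0,b+1]$, and take the positive part. These functions have the required limit, because the perturbation is continuous and is convex on each maximal interval where $x$ is affine.

Functions of this kind approximate every non-positive convex function boundedly almost everywhere, and at $b$ if $\theta=1$. Since any continuous convex function is a non-positive one plus a positive constant, the proof is complete.
\end{proof}

In the simplest case we recover a piece of the kind found in~\cite{Sz06}.

\begin{cor}
Suppose that $E\subset B$ is disjoint from the other components of $B$ and is not exceptional. Then $E$ has exactly one ruled piece, which is joined to the main piece either directly or through one neck. The ruled piece carries a complete extremal metric with scalar curvature $-t$.
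\end{cor}

\begin{proof}
Here $k$ is constant and $Q=L\cdot E-xE^2$. Use $x$ as the coordinate on a ruled piece, and let $H(y)=F_{[a,b]}(\max\{x-y,0\})\geq0$. Then $H''=tQ-k$, so $H$ is a polynomial of degree at most four. By Theorem~\ref{thm:ruledpiece} it has a double zero at the upper end of the piece, and $H=0$, $H'=\theta Q$ at the lower end.

The last paragraph of the proof of Lemma~\ref{lem:nogap} excludes $\theta=0$, so there is at most one ruled piece. There is at least one. Otherwise $tQ=k$ on the whole support of $x$; replacing $x$ by $\max\{x-\ep,0\}$ would then shorten the support and increase $W$ to first order, and it preserves nefness since $Q>0$.

A zero of $H$ in the interior would be double, giving five zeros in all. So $H>0$ there. The momentum profile $H/Q$ then defines the required metric on the normal bundle of $E$, by Hwang-Singer~\cite{HS}.
\end{proof}

\section{Consequences}

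The following is the analogue of the Harder-Narasimhan stratification of a family of vector bundles. For Fano varieties the openness of K-semistability is a theorem of Blum-Liu-Xu~\cite{BLX}.

\begin{cor}\label{cor:families}
In a smooth family of polarised surfaces of non-negative Kodaira dimension over a complex variety, $I$ takes finitely many values and is Zariski upper semicontinuous. In particular K-semistability is Zariski open.
\end{cor}

\begin{proof}
The value of $I$ on a fibre is determined by the set of types of the curves $C$ of bounded degree on it. By Lemma~\ref{lem:types} there are finitely many such sets.

The curves $C$ on all fibres are parametrised by a scheme of finite type. After stratifying it and passing to finite covers, the $Y_C$ and the $E_i$ form smooth families. The type then depends only on which intersection numbers are realised by irreducible curves $\Gamma$ of bounded degree, and this is a constructible condition. By Chevalley's theorem $I$ is a constructible function on the base.

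A positively curved metric on $L$ extends to nearby fibres, so $I$ is upper semicontinuous in the classical topology. The sets $\{I\geq v\}$ are thus constructible and classically closed, hence Zariski closed. K-semistability means that $I$ has its least possible value $\hat S^2V$.
\end{proof}

\begin{cor}
We have $I(X,L)=\alpha+q\log\beta$, with $q$ rational and $\alpha,\beta$ algebraic. This number is algebraic if and only if the optimal family has no neck.
\end{cor}

\begin{proof}
Fix the model, the number of intervals, the divisors $B_t$ on them and the rational coefficients $c$ in Theorem~\ref{thm:main}. Let the $t_j$ and the coefficients $a,b$ vary. The choices giving families in $\cC_C$ form a semialgebraic set over $\Q$. On it $W$ is a rational function over $\Q$ plus a rational combination of the $\log t_j$, so $dW$ is rational.

Stratify this set over the real algebraic numbers, and consider the stratum containing the optimal family. The critical set of $W$ on it is semialgebraic over the same field. Each of its connected components contains an algebraic point, and $W$ is constant on each. By uniqueness, the optimal family has algebraic parameters.

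On $(t_j,t_{j+1})$ write $P_t=A_0+tA_1+A_2/t$. The contribution of this interval to~\eqref{eq:formula} is an algebraic number plus $-2A_2^2\log(t_{j+1}/t_j)$. If there is no neck on the interval then $A_2=0$. Otherwise $A_2^2$ is a negative rational number, by the negative definiteness in the proof of Theorem~\ref{thm:main}. So we can take $q>0$ and $\beta>1$ if there is a neck, and Lindemann's theorem applies.
\end{proof}

\chapter{Minimal ruled surfaces}\label{chap:ruled}

The minimal surfaces which remain are $\PP^2$ and the surfaces $X=\PP(\mathcal E)$ over a curve of genus $g$. Here we can use the momentum construction, as in~\cite{Sz06}. This chapter extends the computation made there to every genus and every bundle.

\section{The optimal family on a ruled surface}

Since $I$ is upper semicontinuous in the classical topology, it cannot decrease under a degeneration whose other fibres are all isomorphic to $X$. If $\mathcal E$ is semistable, it degenerates in this way to a polystable bundle. By the Narasimhan-Seshadri theorem the corresponding surface has a constant scalar curvature metric in every class. So $I=\hat S^2V$ and $D=0$ is optimal, as it is for $\PP^2$.

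Otherwise $X$ has a section $C$ with $C^2<0$. Let $d$ be the degree of $L$ on a fibre, and put $k=2g-2$ and $Q(x)=(L-xC)\cdot C$.

\begin{thm}
If $\mathcal E$ is unstable, the optimal family is $D_t=x(t)C$ with $x(t_0)=d$. It consists of one or two ruled pieces, and in the second case these may be separated by a neck on which $tQ=k$.
\end{thm}

\begin{proof}
Scaling the extension class degenerates $X$ to a split ruled surface with the same numerical data. On the latter, consider a smooth function $H$ on $[0,d]$ which is positive in the interior and satisfies
\[ H(0)=H(d)=0,\qquad H'(0)=Q(0),\qquad H'(d)=-Q(d). \]
By~\cite{HS} it defines a metric with $S=-(k+H'')/Q$ and $\int S^2\omega^2=2\int S^2Q\,dx$.

Minimise this convex functional over all $H\geq0$ in $W^{2,2}$ with these boundary values. Smooth positive $H$ are dense, so the minimum is at least $I(X,L)$. For the minimiser, $S$ is concave, and it is affine wherever $H>0$.

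Let $(a,d)$ be the last component of $\{H>0\}$, let $l=d-a$, and let $\bar x$ be the barycentre of $Q\,dx$ on it. We have $0\leq H'(a)\leq Q(a)$, so integration by parts gives
\[ \int_a^d(x-\bar x)SQ\,dx\geq\frac{l\,(Q(d)-Q(a))}3\Big(1+\frac{kl}{2(Q(a)+Q(d))}\Big). \]
This is positive, because $k\geq-2$ and $Q(d)>l$. So $S$ has positive slope on $(a,d)$, and by concavity it is strictly increasing on $[0,d]$.

On a component of $\{H>0\}$ with both ends in $(0,d)$, the function $H''=-k-SQ$ would be strictly concave and non-negative at the ends. This is impossible, since $H'$ vanishes at both ends. So the zero set of $H$ in $(0,d)$ is connected, and $SQ=-k$ in its interior.

Let $x(t)$ be the inverse function of $t=-S(x)$, extended by zero. Then $x(t)C$ is a convex family on $X$. Changing variables in~\eqref{eq:W}, we find
\[ W=4\Big(S(0)Q(0)+S(d)Q(d)-k\int_0^dS\,dx\Big)-2\int_0^dS^2Q\,dx. \]
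The bracket equals $\int S^2Q\,dx+\int H\,S''$, and the last integral vanishes. Hence $W=2\int S^2Q\,dx\geq I(X,L)$, so the family is optimal.
\end{proof}

\begin{thebibliography}{99}
\addcontentsline{toc}{chapter}{Bibliography}

\bibitem{BKS} T.~Bauer, A.~K\"uronya and T.~Szemberg, \emph{Zariski chambers, volumes, and stable base loci}, J. Reine Angew. Math. \textbf{576} (2004).

\bibitem{BB} R.~Berman and B.~Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem{BLX} H.~Blum, Y.~Liu and C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022).

\bibitem{BHJ} S.~Boucksom, T.~Hisamoto and M.~Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem{BJ22} S.~Boucksom and M.~Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. \textbf{31} (2022).

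\bibitem{BJ23} S.~Boucksom and M.~Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. \textbf{805} (2023).

\bibitem{BJ25} S.~Boucksom and M.~Jonsson, \emph{On the Yau-Tian-Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem{DL} R.~Dervan and E.~Legendre, \emph{Valuative stability of polarised varieties}, Math. Ann. \textbf{385} (2023).

\bibitem{Don02} S.~K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. \textbf{62} (2002).

\bibitem{Don05} S.~K. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. \textbf{70} (2005).

\bibitem{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013).

\bibitem{His16} T.~Hisamoto, \emph{On the limit of spectral measures associated to a test configuration of a polarized K\"ahler manifold}, J. Reine Angew. Math. \textbf{713} (2016).

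\bibitem{His26} T.~Hisamoto, \emph{Lower bound of the Calabi functional and non-Archimedean K-energy}, arXiv:2611.11938.

\bibitem{HS} A.~Hwang and M.~Singer, \emph{A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{KoMa} J.~Koll\'ar and T.~Matsusaka, \emph{Riemann-Roch type inequalities}, Amer. J. Math. \textbf{105} (1983).

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{LSY} C.~Li, L.~Sheng and Y.~Yao, \emph{K-unstable toric varieties and secondary polytopes}, arXiv:2610.05179.

\bibitem{LX} C.~Li and C.~Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).

\bibitem{LW} H.~Li and B.~Wang, \emph{Calabi-energy sublevels, K-stability and Calabi flow}, arXiv:2611.14189.

\bibitem{PR} D.~Panov and J.~Ross, \emph{Slope stability and exceptional divisors of high genus}, Math. Ann. \textbf{343} (2009).

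\bibitem{Ross} J.~Ross, \emph{Unstable products of smooth curves}, Invent. Math. \textbf{165} (2006).

\bibitem{RT} J.~Ross and R.~P. Thomas, \emph{A study of the Hilbert-Mumford criterion for the stability of projective varieties}, J. Algebraic Geom. \textbf{16} (2007).

\bibitem{Sz06} G.~Sz\'ekelyhidi, \emph{Extremal metrics and K-stability}, Ph.D. thesis, Imperial College, 2006.

\bibitem{Sz08} G.~Sz\'ekelyhidi, \emph{Optimal test-configurations for toric varieties}, J. Differential Geom. \textbf{80} (2008).

\bibitem{Tru} A.~Trusiani, \emph{A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem{Xia} M.~Xia, \emph{On sharp lower bounds for Calabi type functionals and destabilizing properties of gradient flows}, Anal. PDE \textbf{14} (2021).

\bibitem{Zh} K.~Zhang, \emph{The optimal destabilizing ray of K-energy}, arXiv:2612.02007.

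\end{thebibliography}

\end{document}
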